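\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\GL}{{\rm GL}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\soc}{{\rm soc}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Finiteness theorems for mod $p$ representations]{Finiteness theorems for finitely presented mod $p$ representations of $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $p$-adic field $F\neq\mathbb Q_p$, Bernstein's finiteness theorems are false for mod $p$ representations of $\GL_2(F)$. We determine a form in which they remain true. Let $\pi$ be a finitely presented mod $p$ representation with a central character. We prove that the subrepresentations of $\pi$ generated at a fixed congruence level satisfy the ascending chain condition, that $\End(\pi)$ is finite over its center modulo a nilpotent ideal, and that $\pi$ is either admissible or contains a compactly induced weight. Over an arbitrary noetherian coefficient ring, we prove that the congruence invariants of a finitely presented representation form a finitely presented Hecke module, and that its endomorphisms satisfy a polynomial identity. This establishes, for every $F$, a consequence of the categorical $p$-adic Langlands conjecture of Emerton, Gee and Hellmann.
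\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The theory of smooth complex representations of a reductive $p$-adic group rests on two finiteness theorems of Bernstein \cite{ber84}. Every finitely generated representation is noetherian, and its endomorphism algebra is a finite module over a finitely generated central subalgebra. Theorems of this kind for coefficient rings in which $p$ is invertible are due to Dat \cite{dat09} and to Dat, Helm, Kurinczuk and Moss \cite{dhkm24}.

The situation in characteristic $p$ is different already for $G=\GL_2(F)$. Here $F$ is a non-archimedean local field with ring of integers $\cO$, uniformizer $\varpi$, and residue field of order $q$ and characteristic $p$. Let $K=\GL_2(\cO)$, let $Z$ be the center of $G$, and let $k$ be an algebraically closed field of characteristic $p$. A \emph{weight} is an irreducible smooth $k$-representation $\sigma$ of $KZ$ with a central character. Barthel and Livn\'e \cite{bl94} showed that
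\[\End_G(\ind_{KZ}^G\sigma)=k[T]\]
for a certain Hecke operator $T$. The supersingular representations are the irreducible quotients of
\[\tau_\sigma=\ind_{KZ}^G\sigma/(T).\]

For $F=\mathbb Q_p$, the representation $\tau_\sigma$ is irreducible \cite{bre03}, and for $p\geq5$ finitely generated representations with a central character are noetherian \cite{deg22}. For every other finite extension of $\mathbb Q_p$, Schraen \cite{sch15} (in degree two) and Wu \cite{wu21} proved that no supersingular representation is finitely presented, so that $\ind_{KZ}^G\sigma$ is not noetherian. The pro-$p$-Iwahori invariants of $\tau_\sigma$ are then infinite dimensional, and explicit bases are known for many weights \cite{sch14,hen19,cjs26}. There are even irreducible representations which are not admissible \cite{le19,gls23,koz26}.

This leaves the problem of whether any part of Bernstein's theorems survives when $F\neq\mathbb Q_p$. The natural place to look is the category of finitely presented representations, which is abelian by a theorem of Shotton \cite{sho20}. Emerton, Gee and Hellmann conjecture that its bounded derived category embeds fully faithfully in the derived category of coherent sheaves on a noetherian formal stack of Galois representations \cite[\S 6.1]{egh22}. For $F=\mathbb Q_p$, see \cite{deg26}. The endomorphism ring of a bounded complex of coherent sheaves satisfies a polynomial identity, as one sees by taking cohomology and pulling back to an affine chart. The conjecture therefore predicts the same for finitely presented representations. As far as we know, this prediction has not been verified for any $F\neq\mathbb Q_p$. We prove it, along with analogues of both of Bernstein's theorems.

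We fix some terminology. Let $R$ be a commutative noetherian ring and put $S=R[z^{\pm1}]$. Any $R$-representation of $G$ or of $KZ$ is an $S$-module, with $z$ acting as the scalar matrix $\varpi$. We say that an $S$-module is \emph{finite} if it is finitely generated. A smooth $R$-representation $\pi$ of $G$ is \emph{finitely presented} if
\begin{equation}\label{fp}
\pi\simeq(\ind_{KZ}^GV)/W,
\end{equation}
where $V$ is a finite smooth representation of $KZ$ and $W$ is a finitely generated subrepresentation. For $n\geq1$, let $K(n)$ be the principal congruence subgroup of level $n$. Let $I(1)\subset K$ be the group of matrices which are upper triangular unipotent modulo $\varpi$.

Our first result holds for local fields of any characteristic.

\begin{theorem}\label{thm-modp}
Let $\pi$ be a finitely presented smooth $k$-representation of $G$ with a central character.
\begin{enumerate}
\item For every weight $\sigma$, the $k[T]$-module $\Hom_{KZ}(\sigma,\pi)$ is finitely generated.
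\item Let $n\geq1$. Every subrepresentation of $\pi$ which is generated by its $K(n)$-invariants is finitely presented. In particular, these subrepresentations satisfy the ascending chain condition.
\item There is a nilpotent ideal $\mathfrak n$ of $\End_G(\pi)$ such that $\End_G(\pi)/\mathfrak n$ is a finite module over a finitely generated central $k$-subalgebra of Krull dimension at most one.
\item The representation $\pi$ is non-admissible if and only if it contains $\ind_{KZ}^G\sigma$ for some weight $\sigma$. Moreover, $\pi$ has an essential subrepresentation
\[\ind_{KZ}^G\sigma_1\oplus\dots\oplus\ind_{KZ}^G\sigma_a\oplus\rho_1\oplus\dots\oplus\rho_b,\]
where $a,b\geq0$, the $\sigma_i$ are weights, and the $\rho_j$ are irreducible and admissible.
\end{enumerate}
\end{theorem}

The second result places no condition on the coefficients or on the center. For a compact open subgroup $J$, write $\cH_R(G,J)=\End_G(\ind_J^GR)$. This algebra acts on the right on $\pi^J$.

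\begin{theorem}\label{thm-ring}
Let $F$ be a finite extension of $\mathbb Q_p$ and let $R$ be a commutative noetherian ring.
\begin{enumerate}
\item Let $J$ be $I(1)$ or $K(n)$. If $\pi$ is a finitely presented smooth $R$-representation of $G$, then $\pi^J$ is a finitely presented $\cH_R(G,J)$-module. The ring $\cH_R(G,J)$ is right coherent.
\item Let $C$ be a bounded complex of smooth $R$-representations of $G$ with finitely presented cohomology. The endomorphism ring of $C$ in the derived category satisfies a polynomial identity.
\end{enumerate}
\end{theorem}

\begin{remark}
The restrictions in Theorem \ref{thm-modp} are needed. The level in (2) must be bounded, since $\ind_{KZ}^G\sigma$ is not noetherian in general. The ideal $\mathfrak n$ in (3) cannot be omitted (see \S\ref{sharp}). Part (4) fails for finitely generated representations, as the irreducible non-admissible ones show.
\end{remark}

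\begin{remark}
We prove only the above consequence of the conjecture in \cite{egh22}, and not the conjecture itself. We also do not treat groups of higher rank, since our arguments depend on cutting a tree along an edge.
\end{remark}

One might try to construct a supersingular representation by dividing $\tau_\sigma$ by its superfluous invariants, of which there are infinitely many, and repeating the process. The next corollary strengthens the theorem of Schraen and Wu by showing that this never succeeds in finitely many steps.

\begin{corollary}\label{cor-ss}
Let $F\neq\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. Suppose that
\[\tau_\sigma=\tau_0\twoheadrightarrow\tau_1\twoheadrightarrow\dots\twoheadrightarrow\tau_m\]
are surjections, each of whose kernels is generated by its $K(n)$-invariants for some $n$. Then $\tau_m$ is finitely presented and is not irreducible, and $\End_G(\tau_m)$ is finite dimensional.
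\end{corollary}

The closest earlier finiteness result is due to Emerton \cite{eme08}, and is used in \cite{sch15,wu21}. In characteristic $p$, it says that a finitely presented module over the monoid
$\left(\begin{smallmatrix}\varpi^{\mathbb N}&\cO\\0&1\end{smallmatrix}\right)$
has unipotent invariants which are finitely generated over a polynomial ring. Proposition \ref{half} is a version of this for arbitrary coefficients. The description of representations by coefficient systems on the tree goes back to Schneider and Stuhler \cite{ss97}, and in characteristic $p$ to Pa\v sk\=unas \cite{pas04} and Hu \cite{hu12}. Examining the outermost part of a vector is the method of the explicit computations in \cite{bl94,bre03,hen19}. We use these outermost parts as leading coefficients, as in Hilbert's basis theorem, so that no explicit computation is required.

Section \ref{basic} contains two lemmas of pure algebra. Leading coefficients on the tree are introduced in Section \ref{prelim}. Sections \ref{modp} and \ref{ring} contain the proofs of the two theorems.

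\section{Two algebraic lemmas}\label{basic}

The first lemma isolates the argument of Hilbert's basis theorem.

\begin{lemma}\label{hilbert}
Let $Y_{j_0}\subset Y_{j_0+1}\subset\cdots$ be finite $S$-modules with union $Y$. Let $\Phi$ be an endomorphism of $Y$ with $\Phi Y_j\subset Y_{j+1}$ for all $j$. Suppose that there are a finite $S$-module $L$ and linear maps $\ell_j:Y_j\to L$, for $j>j_0$, such that
\[\Ker\,\ell_j=Y_{j-1}\quad\text{and}\quad\ell_{j+1}(\Phi y)=\ell_j(y)\ \text{ for all }y\in Y_j.\]
Then $Y$ is finitely generated over $S[\Phi]$.
\end{lemma}

\begin{proof}
The submodules $\ell_j(Y_j)$ of $L$ increase with $j$, so they are constant from some $j_1$ on. For $j>j_1$ we then have $Y_j=\Phi Y_{j-1}+Y_{j-1}$. Hence $Y_{j_1}$ generates $Y$.
\end{proof}

The second lemma uses a theorem of Formanek \cite{for74}: a prime ring which satisfies a polynomial identity and has noetherian center is a finitely generated module over its center.

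\begin{lemma}\label{center}
Let $Y$ be a finitely generated $k[T]$-module and let $A$ be a $k$-subalgebra of $\End_{k[T]}(Y)$. There is a nilpotent ideal $\mathfrak n$ of $A$ such that $A/\mathfrak n$ is a finite module over a finitely generated central $k$-subalgebra of Krull dimension at most one.
\end{lemma}

\begin{proof}
Take a composition series of the torsion submodule of $Y$ as an $A$-module, and one of $Y\otimes_{k[T]}k(T)$ as an $A\otimes_kk(T)$-module. Let $\mathfrak p_1,\dots,\mathfrak p_s$ be the annihilators in $A$ of the factors. Their intersection $\mathfrak n$ is nilpotent. Let $A_i=A/\mathfrak p_i$, with center $C_i$.

We claim that $A_i$ is prime and finite over $C_i$, and that $C_i$ is a finitely generated domain of dimension at most one. For a torsion factor, $A_i$ is a matrix algebra over $k$ and the claim is clear. For the other factors, $A_i$ spans a simple finite dimensional $k(T)$-algebra. Thus $A_i$ is prime and satisfies a polynomial identity, and $C_i$ lies in a finite extension of $k(T)$. By the Cayley--Hamilton theorem, $C_i$ is integral over $k[T]$.

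If $C_i\neq k$, its fraction field is a function field in one variable. Integrality over $k[T]$ shows that $C_i$ lies in all but finitely many valuation rings of this field over $k$, and it does not lie in all of them. The normalization of $C_i$ is therefore the coordinate ring of an affine curve. By the Artin--Tate lemma, $C_i$ is finitely generated. Formanek's theorem now gives the claim.

It follows that $A_i\otimes_{C_i}{\rm Frac}(C_i)$ is simple. So every non-zero ideal of $A_i$ meets $C_i$ non-trivially, and has finite codimension.

Discard repeated and non-minimal members from the list of the $\mathfrak p_i$. This does not change $\mathfrak n$. The image $\mathfrak q_i$ of $\bigcap_{j\neq i}\mathfrak p_j$ in $A_i$ is then non-zero, and
\[\prod_i\mathfrak q_i\subset A/\mathfrak n\subset\prod_iA_i.\]
The algebra $C=k+\prod_i(\mathfrak q_i\cap C_i)$ is central in $A/\mathfrak n$ and has finite codimension in $\prod_iC_i$. By the Artin--Tate lemma it is finitely generated, of dimension at most one. Finally, $\prod_iA_i$ is a finite $C$-module, and hence so is $A/\mathfrak n$.
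\end{proof}

\section{Preliminaries on finitely presented representations}\label{prelim}

In this section $F$ and $R$ are arbitrary. Let $\cT$ be the Bruhat--Tits tree, with vertex set $G/KZ$ and distance $d$. Let $x_0$ be the vertex fixed by $KZ$ and let $B(j)$ be the ball of radius $j$ about it. Put
\[t=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix},\qquad
N_j=\begin{pmatrix}1&\varpi^j\cO\\0&1\end{pmatrix},\qquad
\overline N_j=\begin{pmatrix}1&0\\\varpi^j\cO&1\end{pmatrix}.\]
Then $tN_jt^{-1}=N_{j+1}$ and $t^{-1}\overline N_jt=\overline N_{j+1}$. For $j\in\mathbb Z$, let $x_j=t^jx_0$ and let $e_j$ be the edge $\{x_{j-1},x_j\}$. The group $\overline N_0$ fixes $x_j$ for all $j\geq0$, and $K$ is transitive on each sphere about $x_0$. We write $[g,v]$ for the translate by $g$ of the element of $\ind_{KZ}^GV$ supported on $KZ$ with value $v$ at $1$.

Let $\pi$ be presented as in \eqref{fp}. For a vertex $x=gx_0$, let $V_x\subset\pi$ be the image of $[g,V]$. Given $m\geq0$, put
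\[D_x=\sum_{d(x,y)\leq m}V_y,\qquad D_e=D_x\cap D_y\ \text{ for an edge }e=\{x,y\}.\]
These are finite submodules of $\pi$, and $gD_x=D_{gx}$. Denote by $(x,w)$ the element $w\in D_x$ in the summand $x$ of $\bigoplus_xD_x\simeq\ind_{KZ}^GD_{x_0}$.

\begin{lemma}\label{local}
For all sufficiently large $m$, the kernel of the surjection $\bigoplus_xD_x\to\pi$ is spanned by the elements $(x,w)-(y,w)$, where $e=\{x,y\}$ is an edge and $w\in D_e$.
\end{lemma}

\begin{proof}
Take $m$ so large that $W$ is generated by vectors supported in $B(m)$. Let $\Pi$ be the quotient of $\bigoplus_xD_x$ by the stated elements. Suppose that $d(x,y)\leq m$ and $w\in V_y$. Then $w\in D_{x'}$ for every $x'$ on the geodesic from $x$ to $y$, and so $(x,w)=(y,w)$ in $\Pi$.

Let $\bar v$ denote the image of $[1,v]$ in $\pi$. The identity just proved shows that the $G$-map
\[\ind_{KZ}^GV\to\Pi,\qquad[g,v]\mapsto(gx_0,g\bar v),\]
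is surjective. It also shows that a vector $\sum[g_i,v_i]\in W$ supported in $B(m)$ is sent to $(x_0,\sum g_i\bar v_i)=0$. We obtain a surjection $\pi\to\Pi$ whose composite with $\Pi\to\pi$ is the identity. Hence $\Pi\simeq\pi$.
\end{proof}

From now on $m$ is chosen as in Lemma \ref{local}. For a set $X$ of vertices, put $\pi(X)=\sum_{x\in X}D_x$, and abbreviate $\pi_j=\pi(B(j))$.

\begin{lemma}\label{cut}
Let $\cT'$ be a non-empty subtree of $\cT$. Let $\cB_i$ be the components of its complement, and let $\varepsilon_i$ be the edge joining $\cB_i$ to $\cT'$. Suppose that $w_i\in\pi(\cB_i)$ are almost all zero and that $\sum_iw_i\in\pi(\cT')$. Then $w_i\in D_{\varepsilon_i}$ for all $i$. Equivalently,
\[\pi/\pi(\cT')=\bigoplus_i\pi(\cB_i)/D_{\varepsilon_i}.\]
\end{lemma}

\begin{proof}
Lift $w_i$ to an element of $\bigoplus_xD_x$ supported on $\cB_i$, and lift $-\sum_iw_i$ to one supported on $\cT'$. By Lemma \ref{local}, the sum of these lifts has the form $\sum_{e=\{x,y\}}\big((x,c_e)-(y,c_e)\big)$ with $c_e\in D_e$. Restrict this equality to the vertices of $\cB_i$ and map it to $\pi$. The edges inside $\cB_i$ contribute zero, so $w_i=\pm c_{\varepsilon_i}$.
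\end{proof}

For mod $p$ coefficients, the following proposition is Shotton's theorem \cite{sho20}. We include a proof because we need it for general $R$.

\begin{proposition}\label{abelian}
A finitely generated subrepresentation of a finitely presented representation is finitely presented. So is the kernel of a map between finitely presented representations.
\end{proposition}

\begin{proof}
Let $\pi'\subset\pi$ be finitely generated. Increase $m$ so that $D_{x_0}$ contains generators of $\pi'$, and put $D'_x=D_x\cap\pi'$. Then $\bigoplus_xD'_x\to\pi'$ is surjective.

Let $\sum(x,w_x)$ lie in its kernel, with support in a finite subtree. If this subtree has more than one vertex, choose a leaf $y$ with neighbor $y'$. Lemma \ref{cut} gives $w_y\in D'_y\cap D'_{y'}$. Subtracting $(y,w_y)-(y',w_y)$ removes $y$ from the support. By induction, the kernel is generated over $G$ by the elements $(x_0,w)-(x_1,w)$, where $w$ lies in the finite module $D'_{x_0}\cap D'_{x_1}$. Thus $\pi'$ is finitely presented.

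For the second assertion, the first allows us to consider a surjection $\pi\to\pi''$, with kernel $\pi'$, and it suffices to prove that $\pi'$ is finitely generated. By \eqref{fp} and Frobenius reciprocity, $\Hom_G(\pi'',-)$ commutes with filtered colimits of smooth representations. Now $\pi''$ is the colimit of the quotients $\pi/W'$, with $W'\subset\pi'$ finitely generated. So one of the maps $\pi/W'\to\pi''$ has a section. Then $\pi'/W'$ is a direct summand of $\pi/W'$, and is finitely generated.
\end{proof}

We can now define leading coefficients. Let $j\geq1$, and write $w\in\pi_j$ as
\[w=\sum_{y\in B(j)}w_y,\qquad w_y\in D_y.\]
For $y$ at distance $j$ from $x_0$, let $e(y)$ be the last edge of the geodesic from $x_0$ to $y$. Apply Lemma \ref{cut} to $B(j-1)$. It shows that the classes of $w_y$ in $D_y/D_{e(y)}$ depend only on $w$, and that they all vanish if and only if $w\in\pi_{j-1}$. We call these classes the \emph{outer components} of $w\in\pi_j$. The group $K$ permutes them. Put $\overline D=D_{x_0}/D_{e_0}$, and define
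\begin{equation}\label{lead}
\lambda_j:\pi_j\to\overline D,\qquad\lambda_j(w)=t^{-j}w_{x_j}\bmod D_{e_0}.
\end{equation}
For $h\in K$ fixing $x_j$, we have
\begin{equation}\label{equivariance}
\lambda_j(hw)=(t^{-j}ht^j)\,\lambda_j(w).
\end{equation}

\section{Proof of Theorem \ref{thm-modp}}\label{modp}

In this section $R=k$, and all representations and weights have one fixed central character. There are thus finitely many weights, and finite modules are finite dimensional. For any representation $\pi'$ of $G$, put
\[Y(\pi')=\bigoplus_\sigma\Hom_{KZ}(\sigma,\pi').\]
By Frobenius reciprocity this is a $k[T]$-module, functorial in $\pi'$. It is non-zero whenever $\pi'$ is.

\subsection{Finite generation over $k[T]$}

We recall some facts about a weight $\sigma$ from \cite{bl94} (see also \cite{bre03}). Its dimension is at most $q$. The space $\sigma^{N_0}$ is a line, which maps isomorphically onto the $\overline N_0$-coinvariants of $\sigma$. Let $P$ be the resulting projector of $\sigma$ onto $\sigma^{N_0}$, and let $K^t=K\cap tKt^{-1}$ be the stabilizer of $x_1$ in $K$. For $h\in K^t$, the map $Ph$ is a non-zero multiple of $P$. The action of $T$ on $\varphi\in\Hom_{KZ}(\sigma,\pi)$ is given by
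\begin{equation}\label{hecke}
(T\varphi)(v)=\sum_{h\in K/K^t}ht\,\varphi(Ph^{-1}v).
\end{equation}

Choose $j_0\geq1$ such that $\overline N_{j_0}$ acts trivially on $D_{x_0}$. For $j\geq j_0$, set
\[Y_j=\{\varphi\in\Hom_{KZ}(\sigma,\pi)\mid\varphi(\sigma)\subset\pi_j\},\qquad
\ell_j(\varphi)=\lambda_j\circ\varphi\in\Hom_k(\sigma,\overline D).\]
The spaces $Y_j$ are finite dimensional and exhaust $\Hom_{KZ}(\sigma,\pi)$.

\begin{lemma}\label{shift}
Let $j>j_0$ and $\varphi\in Y_j$. Then:
\begin{enumerate}
\item $\ell_j(\varphi)=0$ if and only if $\varphi\in Y_{j-1}$;
\item $\ell_j(\varphi)\circ P=\ell_j(\varphi)$;
\item $\ell_{j+1}(T\varphi)=\ell_j(\varphi)$.
\end{enumerate}
Moreover, $TY_j\subset Y_{j+1}$ for all $j\geq j_0$.
\end{lemma}

\begin{proof}
The space $\varphi(\sigma)$ is stable under $K$, and $K$ is transitive on the sphere of radius $j$. So if the outer component at $x_j$ vanishes on $\varphi(\sigma)$, then all outer components do. This proves (1).

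Since $t^{-j}\overline N_0t^j=\overline N_j$ acts trivially on $\overline D$, formula \eqref{equivariance} shows that $\ell_j(\varphi)$ factors through the $\overline N_0$-coinvariants of $\sigma$. This is (2).

The term of \eqref{hecke} indexed by $h$ lies in $\pi(htB(j))$. The ball $htB(j)$ has center $hx_1$, so it is contained in $B(j+1)$. This gives the last assertion. The same ball contains $x_{j+1}$ only if $hx_1=x_1$. Hence only the term $h=1$ contributes to $\lambda_{j+1}$. By \eqref{lead},
\[\lambda_{j+1}\big((T\varphi)(v)\big)=\lambda_{j+1}\big(t\varphi(Pv)\big)=\lambda_j\big(\varphi(Pv)\big),\]
and (3) follows from (2).
\end{proof}

Lemmas \ref{shift} and \ref{hilbert} prove Theorem \ref{thm-modp} (1). In particular, $Y(\pi)$ is a noetherian $k[T]$-module.

\subsection{Subrepresentations of bounded level}

We write $\soc^i$ for the $i$-th term of the socle filtration for $K$, with $\soc^0=0$.

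\begin{proposition}\label{socle}
Let $\pi'$ be any subrepresentation of $\pi$. For every $i\geq0$, the space $\soc^i\pi'$ is contained in a finitely generated subrepresentation of $\pi'$.
\end{proposition}

\begin{proof}
We argue by induction on $i$, for all pairs $\pi'\subset\pi$ at once. The case $i=0$ is trivial. The $k[T]$-module $Y(\pi')$ is a submodule of $Y(\pi)$, so it has finitely many generators. Their images generate a finitely generated subrepresentation $\pi''$ of $\pi'$. By \eqref{hecke} we have $Y(\pi'')=Y(\pi')$, and thus $\soc^1\pi'\subset\pi''$.

The quotient $\pi/\pi''$ is finitely presented, and $\soc^i\pi'$ maps into $\soc^{i-1}(\pi'/\pi'')$. By induction, the latter lies in a finitely generated subrepresentation of $\pi'/\pi''$. Its preimage in $\pi'$ is finitely generated and contains $\soc^i\pi'$.
\end{proof}

Suppose now that $\pi'$ is generated by its $K(n)$-invariants. These invariants lie in $\soc^i\pi'$, where $i$ is the Loewy length of $k[K/K(n)]$. By Propositions \ref{socle} and \ref{abelian}, $\pi'$ is finitely presented. The union of an ascending chain of such subrepresentations is again generated by its $K(n)$-invariants. It is therefore finitely generated, and the chain is stationary. This proves Theorem \ref{thm-modp} (2).

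\subsection{Endomorphisms}

Let $\mathfrak a$ be the kernel of
\[\End_G(\pi)\to\End_{k[T]}(Y(\pi)).\]
An element of $\mathfrak a$ kills $\soc^1\pi$, and so it maps $\soc^i\pi$ into $\soc^{i-1}\pi$ for every $i\geq1$. The finite dimensional space $D_{x_0}$ generates $\pi$ and lies in $\soc^i\pi$ for some $i$. For this $i$ we get $\mathfrak a^i=0$. Theorem \ref{thm-modp} (3) follows on applying Lemma \ref{center} to $\End_G(\pi)/\mathfrak a$.

\subsection{Compactly induced subrepresentations}

\begin{lemma}\label{injective}
Let $j>j_0$ and $\varphi\in Y_j\setminus Y_{j-1}$. The map $\ind_{KZ}^G\sigma\to\pi$ given by $[g,v]\mapsto g\varphi(v)$ is injective.
\end{lemma}

\begin{proof}
Put $\ell=\ell_j(\varphi)$. By Lemma \ref{shift}, we have $\ell=\ell\circ P\neq0$. As $P$ has rank one, $\ell(v)\neq0$ exactly when $Pv\neq0$.

For non-zero $v\in\sigma$, let $\Sigma(v)$ be the set of $h\in K/K^t$ with $Ph^{-1}v\neq0$. It is non-empty because $\sigma$ is irreducible. If it had just one element, the sets $\Sigma(hv)$ would run through all $q+1$ singletons in $K/K^t$. The corresponding translates of $v$ would be linearly independent, contrary to $\dim\sigma\leq q$. Thus $\Sigma(v)$ has at least two elements.

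Consider a non-zero vector $\sum_i[g_i,v_i]$, where the vertices $g_ix_0$ are distinct and the $v_i$ are non-zero. Number the terms so that $r=d(x_0,g_1x_0)$ is maximal. At most one neighbor of $g_1x_0$ is closer to $x_0$ than $g_1x_0$ is. We may therefore choose $h\in\Sigma(v_1)$ with $d(x_0,g_1hx_1)=r+1$.

The vertex $y=g_1hx_j$ is at distance $r+j$ from $x_0$. For $i\neq1$, the geodesic from $g_ix_0$ to $y$ passes through $g_1x_0$, so $y\notin g_iB(j)$. Consequently the outer component at $y$ of $\sum_ig_i\varphi(v_i)\in\pi_{r+j}$ comes from the first term alone. It equals $g_1ht^j\,\ell(h^{-1}v_1)$, which is non-zero.
\end{proof}

Let $\pi'$ be a non-zero subrepresentation of $\pi$. We distinguish two cases.

Suppose first that $Y(\pi')$ is infinite dimensional. For some $\sigma$, there is then a map $\varphi\in\Hom_{KZ}(\sigma,\pi')$ outside $Y_{j_0}$. By Lemma \ref{injective}, $\pi'$ contains $\ind_{KZ}^G\sigma$. In this case $\pi'$ is not admissible.

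Suppose next that $Y(\pi')$ is finite dimensional. For each $n$, the $k[K/K(n)]$-module $\pi'^{K(n)}$ has a finite dimensional socle, and so is finite dimensional. Thus $\pi'$ is admissible. Choose a non-zero subrepresentation of $\pi'$ whose $K(1)$-invariants have minimal dimension. These invariants generate an irreducible admissible subrepresentation.

As $\ind_{KZ}^G\sigma$ is not admissible, the case $\pi'=\pi$ gives the first assertion of Theorem \ref{thm-modp} (4).

For the second, a direct sum of non-zero subrepresentations of $\pi$ gives a direct sum of non-zero submodules of the noetherian module $Y(\pi)$. So there is a finite direct sum of the form stated in the theorem to which no further summand can be added. We have seen that every non-zero subrepresentation contains a compactly induced weight or an irreducible admissible representation. Hence this direct sum is essential. The proof of Theorem \ref{thm-modp} is complete.

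\begin{proof}[Proof of Corollary \ref{cor-ss}]
By Theorem \ref{thm-modp} (2) and induction, every $\tau_i$ is finitely presented. If $\tau_m$ were irreducible, it would be supersingular, and the kernel of $\ind_{KZ}^G\sigma\to\tau_m$ would be finitely generated by Proposition \ref{abelian}. This is excluded by \cite[Theorem 1.1]{wu21}. Finally, $\End_G(\tau_m)$ embeds in $\Hom_G(\tau_\sigma,\tau_m)$, which is the kernel of $T$ on $\Hom_{KZ}(\sigma,\tau_m)$. This kernel is finite dimensional by Theorem \ref{thm-modp} (1).
\end{proof}

\section{Proof of Theorem \ref{thm-ring}}\label{ring}

Now $F$ is a finite extension of $\mathbb Q_p$ and $R$ is arbitrary. Put $a=n$ if $J=K(n)$, and $a=0$ if $J=I(1)$. In both cases $J$ fixes the two ends of $e_a$ and meets the upper unipotent group in $N_a$. The Iwahori decomposition of $J$ gives
\[JtJ=\coprod_{u\in N_a/N_{a+1}}utJ.\]
This double coset acts on $\pi^J$ by
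\[Uw=\sum_{u\in N_a/N_{a+1}}utw.\]
The elements of $S$, and the elements of $G$ normalizing $J$, also act on $\pi^J$ through $\cH_R(G,J)$.

\subsection{Invariants on a half-tree}

Let
\[\cB_a=\{ux_j\mid u\in N_a,\ j\geq a\}\]
be the half-tree on the side of $e_a$ containing $x_a$. We have $d(x_0,ux_j)=j$ and $t\cB_a=\cB_{a+1}$. The complement of $x_a$ in $\cB_a$ is the disjoint union of the $u\cB_{a+1}$, for $u\in N_a/N_{a+1}$. Put $M=\pi(\cB_a)$. This module is stable under $J$ and $t$, so $U$ preserves $M^J$.

\begin{proposition}\label{half}
The $S[U]$-module $M^J$ is finitely generated.
\end{proposition}

\begin{proof}
For $j\geq a$, let $Y_j=\pi(\cB_a\cap B(j))^J$. These are finite modules with union $M^J$, and $UY_j\subset Y_{j+1}$. For $j>a$, let $\ell_j$ be the restriction of $\lambda_j$ to $Y_j$. It vanishes on $Y_{j-1}$.

Write $w\in Y_j$ as $\sum w_y$, with $y\in\cB_a\cap B(j)$ and $w_y\in D_y$. The group $N_a$ fixes $w$ and is transitive on the vertices of $\cB_a$ at distance $j$ from $x_0$. So if $\ell_j(w)=0$, then $w_y\in D_{e(y)}$ for all these vertices. Since $j>a$, the other end of $e(y)$ lies in $\cB_a\cap B(j-1)$. Hence $w\in Y_{j-1}$.

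Next, $Uw=\sum_{u,y}utw_y$, with $utw_y\in D_{uty}$. Represent the trivial coset by $u=1$. Then $uty=x_{j+1}$ only for $u=1$ and $y=x_j$. By \eqref{lead}, we get $\ell_{j+1}(Uw)=\ell_j(w)$. The proposition follows from Lemma \ref{hilbert}.
\end{proof}

\subsection{Invariants on the whole tree}

Let $E=D_{e_a}$. We claim that there are a finite $J$-stable submodule $E'\subset\pi$ and elements $g_1,\dots,g_s$ normalizing $J$ such that
\begin{equation}\label{branches}
\pi/E'=\bigoplus_{i=1}^sg_i(M/E).
\end{equation}
For $J=K(n)$, the components of the complement of $B(n-1)$ are translates $g_i\cB_n$ with $g_i\in K$. Lemma \ref{cut} then gives \eqref{branches}, with $E'=\pi_{n-1}$. For $J=I(1)$, the matrix $\beta=\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right)$ normalizes $J$ and reverses $e_0$. Lemma \ref{cut} gives $M\cap\beta M=E$, so we may take $E'=E$, $g_1=1$ and $g_2=\beta$.

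\begin{proposition}\label{whole}
The $S$-module $\pi^J/\sum_ig_iM^J$ is finite. Consequently, $\pi^J$ is finitely generated over $\cH_R(G,J)$.
\end{proposition}

\begin{proof}
The cokernel $Q$ of $M^J\to(M/E)^J$ embeds in the continuous cohomology group $H^1(J,E)$. The compact $p$-adic analytic group $J$ is topologically finitely generated, and a continuous cocycle is determined by its values on topological generators. Thus $H^1(J,E)$ is a subquotient of a finite sum of copies of $E$, and $Q$ is finite.

By \eqref{branches}, there is an exact sequence
\[E'^J\longrightarrow\pi^J\Big/\sum_ig_iM^J\longrightarrow\bigoplus_ig_iQ.\]
Its outer terms are finite, which proves the first assertion. The second follows from Proposition \ref{half}.
\end{proof}

Write $\cH=\cH_R(G,J)$ and $X=\ind_J^GR$. The representation $X$ is finitely presented, and $X^J=\cH$. Any vectors $w_1,\dots,w_r\in\pi^J$ define a map $f:X^r\to\pi$, and the module of $\cH$-linear relations among them is $(\Ker\,f)^J$. This module is finitely generated, by Propositions \ref{abelian} and \ref{whole}.

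Taking the $w_i$ to be generators of $\pi^J$ shows that $\pi^J$ is finitely presented. Taking $\pi=X$ shows that every finitely generated right ideal of $\cH$ is finitely presented. This proves Theorem \ref{thm-ring} (1).

\subsection{Polynomial identities}

Recall the standard polynomial
\[{\rm St}_c=\sum_{\gamma\in\mathfrak S_c}{\rm sgn}(\gamma)\,X_{\gamma(1)}\cdots X_{\gamma(c)}.\]
It is multilinear and alternating, so it vanishes on any ring which is spanned over its center by fewer than $c$ elements.

Choose $J=K(n)$ such that $\pi^J$ generates $\pi$. Then $\End_G(\pi)$ embeds in $\End_\cH(\pi^J)$. If $\pi^J$ has $r$ generators, the latter ring is a quotient of a subring of the matrix ring $M_r(\cH)$.

By Bernstein's theorem \cite{ber84}, $\cH_{\mathbb C}(G,J)$ is a finite module over its center. Hence $M_r(\cH_{\mathbb C}(G,J))$ satisfies ${\rm St}_c$ for some $c$, and so does its subring $M_r(\cH_{\mathbb Z}(G,J))$. The double cosets form a basis of the Hecke algebra over any ring, so $\cH=R\otimes_{\mathbb Z}\cH_{\mathbb Z}(G,J)$. By multilinearity, $M_r(\cH)$ satisfies ${\rm St}_c$. Therefore $\End_G(\pi)$ does too.

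Finally, let $C$ have finitely presented cohomology, concentrated in $b$ consecutive degrees. By the preceding paragraph, $\prod_i\End_G(H^i(C))$ satisfies ${\rm St}_c$ for some $c$. Induction on the truncations of $C$ shows that a composite of $b$ endomorphisms, each inducing zero on cohomology, is zero. So $\End(C)$ satisfies the product of $b$ copies of ${\rm St}_c$ in disjoint sets of variables. This proves Theorem \ref{thm-ring} (2).

\subsection{A remark on the nilpotent ideal}\label{sharp}

Let $J=K(1)Z$ and $\pi=\ind_J^Gk$. This representation is finitely presented and has trivial central character. We show that $\End_G(\pi)$ is not right noetherian. In particular, it is not finite over a finitely generated central subalgebra.

Identify $\End_G(\pi)$ with $\pi^J$ as a right module over itself. The subspace $\pi^{KZ}$ is infinite dimensional, because $KZ\backslash G/J$ is infinite. Let $w\in\pi^{KZ}$. A double coset $JgJ$ sends $w$ to
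\[\sum_{u\in K(1)/(K(1)\cap gJg^{-1})}ugw.\]
For $g\in KZ$, this is $w$. For $g\notin KZ$, the vector $gw$ is fixed by $K(1)\cap gKZg^{-1}$, which strictly contains $K(1)\cap gJg^{-1}$. Indeed, the Cartan decomposition reduces this to the case $g=t^j$ with $j\geq1$, where $N_j$ lies in the first group and not in the second. The index is a positive power of $p$, so the sum is zero.

Thus every subspace of $\pi^{KZ}$ is a right ideal, and $\End_G(\pi)$ is not right noetherian. Hence the ideal $\mathfrak n$ cannot be removed from Theorem \ref{thm-modp} (3).

\end{document}
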